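\documentclass{IEEEtran}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[ruled]{algorithm2e}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator*{\avg}{avg}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\bigO{\mathcal{O}}

\begin{document}
\title{Parallel $\ell_0$-decoding of spectra:\\ a subquadratic sparse FFT in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give two algorithms, Tree-$\ell_0$ and Tree-$\ell_2$, for computing a sparse Fourier transform on $\Z_n^d$, where $n$ is a power of two and the dimension $d$ is arbitrary. Let $N=n^d$. For a worst-case signal with $k$ nonzero Fourier coefficients, earlier algorithms with polynomial dependence on $\log N$ take time at least quadratic in $k$, and their main subroutine has a conditional quadratic lower bound. Tree-$\ell_0$ recovers such a signal exactly in $k^{1.63}\poly(\log N)$ operations from $k^{1+o(1)}\poly(\log N)$ non-adaptive samples. It uses a parallel updating strategy, like that of expander $\ell_0$-decoding, on a chain of subgroups. The residual is then needed only on a few large combinatorial cubes, where it can be computed by matrix multiplication. Tree-$\ell_2$ applies to arbitrary signals and finds every coefficient that holds a $1/k$ fraction of the energy in $k^{1+\varepsilon}\poly(\log N)$ operations. Iterating it gives a noise-tolerant sparse Fourier transform with the $\ell_\infty/\ell_2$ guarantee, again with exponent $1.63$.
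\end{abstract}

\section{Introduction}

The sparse Fourier transform problem is to find the $k$ dominant Fourier coefficients of a signal of length $N$ while reading only a small part of it \cite{GL,KM,GGIMS,HIKP}. In its exact form, the signal $f:\Z_n^d\to\C$ has at most $k$ nonzero coefficients, and all of them must be returned. Throughout, $N=n^d$ and $n$ is a power of two.

Two extreme cases can be solved in $k\poly(\log N)$ time. When $d=1$, window functions sort the frequencies into about $k$ buckets \cite{HIKP}. When $n=2$, restriction to a random subspace does the same \cite{Levin,AZKK}. Neither method covers the general case. A window loses a factor of $\log N$ in each dimension, and already for $n=4$ there are spectra that no subgroup of size close to $k$ separates.

\subsection{Dimension-independent sparse Fourier transforms}

An algorithm is \emph{dimension-independent} if its cost is polynomial in $k$ and $\log N$ for all $n$ and $d$. Kapralov, Velingker and Zandieh \cite{KVZ} solved the exact problem in $k^3\poly(\log N)$ time. Bringmann, Kapralov, Makarov, Nakos, Yagudin and Zandieh \cite{BKMNYZ} reduced this to almost quadratic time.

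Both algorithms repeatedly subtract the frequencies found so far from new samples. It is shown in \cite{BKMNYZ} that evaluating $k$ frequencies at $k$ arbitrary points needs essentially quadratic time under the Orthogonal Vectors Hypothesis. This left open whether the transform itself can be computed in strongly subquadratic time. We show that it can.

\subsection{Main contributions}

Our exact algorithm resembles the Parallel-$\ell_0$ decoder of Mendoza-Smith and Tanner \cite{MT} for expander measurements. They assume that the signal is \emph{dissociated}, so that different subsets of its entries have different sums. A value that is repeated among the measurements of a coordinate is then a true entry. All such entries can be updated together, and the residual has to be recomputed only $\bigO(\log k)$ times.

For Fourier sampling, this batching decides the running time. An algorithm that computes few residuals, each on a large set of its own choosing, can choose sets with additive structure.

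\begin{definition}[Cubes]\label{def:cube}
A \emph{cube} of size $2^s$ in an abelian group is a list
\begin{equation}
\Big(t_0+\sum_{i=1}^s\beta_it_i\Big)_{\beta\in\{0,1\}^s},
\end{equation}
with repetitions kept. It is a \emph{random cube} if $t_0,\dots,t_s$ are independent and uniform.
\end{definition}

Evaluating a sparse signal on a cube is a rectangular matrix product. Cubes also supply a substitute for dissociation, which we cannot assume. A sum of $m$ characters may cancel at most points, but it is unlikely to cancel on all of a random cube of size $4m$. We therefore decode groups of frequencies in order of increasing size, updating all groups of a given size in parallel.

\begin{theorem}[Exact recovery]\label{th:exact}
Let $f:\Z_n^d\to\C$ have at most $k$ nonzero Fourier coefficients. With probability at least $0.9$, Tree-$\ell_0$ returns $\hat f$ exactly. It uses $k^{1+o(1)}\poly(\log N)$ non-adaptive samples and $k^{1.63}\poly(\log N)$ operations.
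\end{theorem}

The theorem places no condition on the support or on the sizes of the coefficients. The next two results allow signals that are not sparse. We normalise so that $\|f\|^2=\E_t|f(t)|^2=\|\hat f\|_2^2$.

\begin{theorem}[Large coefficients]\label{th:heavy}
Fix $\varepsilon>0$. Given $k$, a bound $U\ge\|f\|$ and access to any $f:\Z_n^d\to\C$, one can list the nonzero entries of a vector $z$ such that
\begin{equation}
\|z-\hat f\|_\infty\le U/\sqrt k
\end{equation}
with probability at least $1-\delta$. This takes $k^{1+\varepsilon}\poly(\log N)\log(2/\delta)$ operations and non-adaptive samples.
\end{theorem}

Let $\hat f_{-k}$ be $\hat f$ with its $k$ largest entries set to zero.

\begin{theorem}[Recovery in noise]\label{th:noise}
Fix $\varepsilon>0$. Suppose we are given $\sigma>0$ and $\Gamma\ge2$ with $\|\hat f_{-k}\|_2\le\sigma\sqrt k$ and $\|\hat f\|_\infty\le\Gamma\sigma$. With probability at least $0.9$, one can find a $2k$-sparse $\hat e$ with
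\begin{equation}
\|\hat f-\hat e\|_\infty\le8\sigma,\qquad\|\hat f-\hat e\|_2\le12\sigma\sqrt k.
\end{equation}
Up to factors $\poly(\log N,\log\Gamma)$, this takes $k^{1+\varepsilon}$ non-adaptive samples and $k^{1.63}$ operations.
\end{theorem}

In the last two theorems the degree of the polynomial depends on $\varepsilon$. We do not obtain almost linear time in Theorems \ref{th:exact} and \ref{th:noise}. Section \ref{sec:discussion} identifies the one step that prevents it.

\subsection{Outline}

Section \ref{sec:background} fixes notation and proves three facts about cubes. Section \ref{sec:prior} describes earlier algorithms and what we take from them. Section \ref{sec:exact} develops Tree-$\ell_0$ and proves Theorem \ref{th:exact}. Section \ref{sec:noise} develops Tree-$\ell_2$ and proves Theorems \ref{th:heavy} and \ref{th:noise}.

\section{Background}\label{sec:background}

\subsection{Notation}

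Logarithms are to base two. Put $G=\Z_n^d$, $L=\log N$ and $\zeta=\exp(2\pi i/n)$. The characters of $G$ are $\chi_\xi(t)=\zeta^{\langle\xi,t\rangle}$, and
\begin{equation}
f=\sum_\xi\hat f(\xi)\chi_\xi,\qquad\hat f(\xi)=\E_tf(t)\overline{\chi_\xi(t)}.
\end{equation}
The nonzero summands are the \emph{terms} of $f$.

For a character $\nu$ of a subgroup $K$, the \emph{component} $f_\nu$ is the sum of the terms whose characters restrict to $\nu$. For $t\in G$ and $w\in K$,
\begin{equation}\label{eq:components}
f(t+w)=\sum_\nu f_\nu(t)\,\nu(w).
\end{equation}
If $K\subset K'$, the characters of $K'$ that restrict to $\nu$ are the \emph{children} of $\nu$.

As in \cite{KVZ,BKMNYZ}, we count exact arithmetic operations on complex numbers. Comparisons, samples of $f$ and operations on $\bigO(L)$-bit integers also have unit cost, and $\zeta$ is given. One value of a character then costs $\bigO(L)$ operations.

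\subsection{Cubes}

A \emph{pattern} is a list of cubes. Its \emph{length} is the number of cubes, and its \emph{size} is the sum of their sizes. We write $\sqcup$ for concatenation. The sum of two cubes is a cube, so the sum of two patterns is a pattern, and both length and size multiply.

\begin{lemma}[Cube averages]\label{lem:avg}
Let $\varphi$ be a complex function on a finite abelian group. Its average over a random cube of size $M$ has mean $\E\varphi$ and variance at most $\E|\varphi|^2/M$.
\end{lemma}
\begin{IEEEproof}
Take two points of the cube with different indices $\beta$. Their difference does not involve $t_0$ and contains some $t_i$ with coefficient $\pm1$, so it is uniform. The first point is uniform given $t_1,\dots,t_s$. Hence the points are uniform and pairwise independent.
\end{IEEEproof}

\begin{lemma}[Limited cancellation]\label{lem:cancel}
If $g\ne0$ has at most $m$ terms, then it vanishes on a random cube of size at least $4m$ with probability at most $1/4$.
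\end{lemma}
\begin{IEEEproof}
Let $c=\hat g(\xi)$ have the largest modulus, so that $\|g\|^2\le m|c|^2$. The cube average of $g\overline{\chi_\xi}$ has mean $c$ and variance at most $|c|^2/4$. By Chebyshev's inequality it is zero with probability at most $1/4$.
\end{IEEEproof}

An $m\times m^2$ matrix can be multiplied by an $m^2\times m$ matrix in $\bigO(m^{3.252})$ operations \cite{LU}. Put $\gamma=1.626$.

\begin{lemma}[Evaluation on cubes]\label{lem:eval}
A signal given as a list of at most $X$ terms can be evaluated on a pattern of length $\ell$ and size at most $X$ in $\bigO(\ell X^\gamma L)$ operations.
\end{lemma}
\begin{IEEEproof}
Divide the generators of a cube into two halves. This writes the cube as $C_1+C_2$, where both cubes have size $\bigO(\sqrt X)$. For $u\in C_1$ and $v\in C_2$,
\begin{equation}
g(u+v)=\sum_\xi\chi_\xi(u)\cdot\hat g(\xi)\chi_\xi(v).
\end{equation}
This is the product of an $\bigO(\sqrt X)\times X$ matrix and an $X\times\bigO(\sqrt X)$ matrix. Forming them costs $\bigO(X^{3/2}L)$, and multiplying them costs $\bigO(X^\gamma)$.
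\end{IEEEproof}

This use of matrix multiplication is the transposed form of a standard method for multipoint evaluation; see N\"usken and Ziegler \cite{NZ}.

\section{Overview of prior art}\label{sec:prior}

Table \ref{tab:summary} compares the bounds for worst-case supports. We know of no earlier dimension-independent algorithm that is strongly subquadratic in $k$, with or without noise.

\subsection{Hashing into buckets}

Window methods give the strongest guarantees in fixed dimension, but their cost is exponential in $d$ \cite{HIKP,IK,Kap}. Nakos, Song and Wang \cite{NSW} use $k\poly(\log N)$ samples in every dimension, with time at least $N$. For $n=2$, hashing by subspaces underlies \cite{Levin,SHV,AZKK}, and Cheraghchi and Indyk \cite{CI} relate it to lossless expanders. Lattice methods such as \cite{KPV} sample a function on the continuous torus at points outside the grid, which our model does not allow.

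\subsection{Searching a tree of subgroups}

Goldreich and Levin \cite{GL} and Kushilevitz and Mansour \cite{KM} refine a frequency one bit at a time and discard branches of low energy. Akavia, Goldwasser and Safra \cite{AGS} extend this to all finite abelian groups. In its direct form, the search tests about $k$ branches against at least $k$ samples each.

\subsection{Adaptive aliasing filters}

The algorithms of \cite{KVZ,BKMNYZ} build a filter for one node of such a tree at a time. The algorithm of \cite{BKMNYZ} guesses the number of frequencies below a node, and revisits the node with a larger guess when necessary. Its time is $k^22^{\bigO(\sqrt{\log k\log\log N})}\poly(\log N)$. The same paper gives a cubic algorithm for signals whose noise is small compared with their large coefficients.

\subsection{Discussion}

With \cite{MT} we share parallel updating against a common residual and the acceptance of repeated values. The latter rule goes back to Xu and Hassibi \cite{XH}. Increasing guesses for the size of a subtree come from \cite{BKMNYZ}, and adding one variable at a time comes from Zippel \cite{Zippel}. The decoders for a single layer in Lemma \ref{lem:split} are standard. Section \ref{sec:noise} uses the search of \cite{KM} and the thresholding iteration of \cite{IK}. What is new is the way these are composed: all nodes at one depth share the same samples, and those samples form a short list of cubes.

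\begin{table}[!t]
\centering
\begin{tabular}{|l|c|c|}
\hline
Algorithm & Signal & Time\\\hline
\cite{Kap} & any & $k(\log N)^{\bigO(d)}$\\
\cite{NSW} & any & $N$\\
\cite{KVZ} & $k$-sparse & $k^3$\\
\cite{BKMNYZ} & $k$-sparse & $k^{2+\varepsilon}$\\
\cite{BKMNYZ} & small noise & $k^3$\\\hline\hline
Theorem \ref{th:exact} & $k$-sparse & $k^{1.63}$\\
Theorem \ref{th:noise} & any & $k^{1.63}$\\\hline
\end{tabular}
\caption{Sparse Fourier transforms on $\Z_n^d$, omitting factors polynomial in $\log N$ and, with noise, $\log\Gamma$.}
\label{tab:summary}
\end{table}

\section{Main contributions: Parallel decoding along a chain}\label{sec:exact}

By increasing $k$ we may assume that it is a power of two with $k\ge\max(L,4)$. This changes the bounds by a factor $\poly(L)$. Put
\begin{equation}
r=2\log k+5,\quad\lambda=\lceil\sqrt r\,\rceil,\quad D=2\lambda+2,
\end{equation}
and $R=C\log k$, where $C$ is a large integer constant.

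Draw $g_1,\dots,g_r\in G$ independently and uniformly. We build subgroups $\{0\}=K_0\subset\dots\subset K_D=G$. \emph{Layer $j$} obtains $K_j$ by adding generators to $K_{j-1}$, as follows.
\begin{itemize}
\item For $1\le j\le\lambda$, the \emph{cyclic} layer $j$ adds $g_j$.
\item The \emph{plain} layer $\lambda+1$ adds $2^\lambda g_1,\dots,2^\lambda g_r$.
\item For $1\le i\le\lambda$, the \emph{binary} layer $\lambda+1+i$ adds $2^{\lambda-i}g_1,\dots,2^{\lambda-i}g_r$.
\item The \emph{plain} layer $D$ adds the $d$ unit vectors.
\end{itemize}
Cyclic layers separate frequencies whose difference has large order, and binary layers separate the rest. Each layer before the last will cost a factor $\poly(\log k)$, so it matters that $D=\bigO(\sqrt{\log k})$.

A character of $K_j$ is stored by its \emph{label}, the list of its values on all generators added so far, written as exponents of $\zeta$. At depth $D$, the last $d$ entries of the label of $\chi_\xi$ are $\xi$.

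\subsection{Technical lemmas}

\begin{lemma}[Plain layers do not branch]\label{lem:plain}
With probability at least $31/32$, both plain layers $j$ have the following property. Any two characters occurring in $f$ that agree on $K_{j-1}$ also agree on $K_j$.
\end{lemma}
\begin{IEEEproof}
Let $\Delta\ne0$ be the difference of two frequencies. The events $\chi_\Delta(g_i)=1$ are independent, and each has probability $1/\mathrm{ord}(\Delta)$.

A violation at layer $\lambda+1$ needs $2^\lambda\Delta\ne0$ and $\chi_\Delta(g_i)=1$ for all $i\le\lambda$. Its probability is at most $2^{-\lambda^2}\le2^{-r}$. A violation at layer $D$ needs $\chi_\Delta(g_i)=1$ for all $i\le r$, which has probability at most $2^{-r}$. There are fewer than $k^2/2$ pairs, and $k^22^{-r}=1/32$.
\end{IEEEproof}

\begin{lemma}[Decoding one layer]\label{lem:split}
For every layer $j$ and power of two $h\le2k$, there are a random pattern $W_j(h)$ in $K_j$ and a procedure \textsc{Split} with the following properties.
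\begin{enumerate}
\item The pattern has length at most $p_j$ and size at most $p_jh$, where $p_j=16(r+1)R$ for $j<D$ and $p_D=d+1$.
\item Let $\nu$ be a character of $K_{j-1}$. Let $\varphi=\sum_\mu c_\mu\mu$ be a fixed combination of at most $h$ children of $\nu$, or of at most one child if the layer is plain. Given $\nu$ and the values of $\varphi$ on $W_j(h)$, \textsc{Split} returns exactly the pairs $(\mu,c_\mu)$ with $c_\mu\ne0$, except with probability $2^{r-R}$.
\item On every input it takes $h\poly(L)$ operations and returns at most $h$ pairs, whose labels extend the given one.
\end{enumerate}
The pattern does not depend on $\nu$.
\end{lemma}
\begin{IEEEproof}
If a step below cannot be carried out, or more than $h$ pairs are produced, \textsc{Split} returns the empty list.

\emph{Cyclic layer.} Take the points $sg_j$ for $0\le s<2h$. They form a cube with generators $g_j,2g_j,\dots,hg_j$. We have
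\begin{equation}
\varphi(sg_j)=\sum_\mu c_\mu\,\mu(g_j)^s,
\end{equation}
and distinct children have distinct values $\mu(g_j)$. We apply Prony's method \cite{BT,KL}. The polynomial $P(z)=\prod_\mu(z-\mu(g_j))$ is the minimal recurrence of these $2h$ values. Once its roots are known, the $c_\mu$ solve a transposed Vandermonde system. Both steps, and polynomial division and gcd in degree $h$, cost $h\poly(\log 2h)$ field operations \cite{KL,GG}.

The roots have the form $\zeta^x$, and we find the exponents bit by bit, as in \cite{Moenck}. Suppose $P_u$ is the factor of $P$ with the roots $\zeta^x$, $x\equiv u\pmod{2^i}$. Put $m=n/2^{i+1}$. Then $\gcd(P_u,z^m-\zeta^{um})$ has the roots with $x\equiv u\pmod{2^{i+1}}$, and its cofactor has the others. We compute $z^m$ modulo $P_u$ by repeated squaring and drop constant factors. The degrees sum to at most $h$ at each of the $\log n$ stages, so the cost is $h\poly(L)$.

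\emph{Plain layer.} Sample at $0$ and at each new generator $u$. If $\varphi(0)=0$, return nothing. Otherwise $c_\mu=\varphi(0)$ and $\mu(u)=\varphi(u)/\varphi(0)$. The exponent of $\mu(u)$ is found as above.

\emph{Binary layer.} Let $u_1,\dots,u_r$ be the new generators. The label of $\nu$ contains $\nu(2u_l)$, which is an even power of $\zeta$. Fix a square root $\tau_l$ of it. Every child satisfies $\mu(u_l)=(-1)^{\alpha_l}\tau_l$ and is determined by $\alpha\in\{0,1\}^r$. For $v\in\Z^r$,
\begin{equation}
\psi(v):=\varphi\Big(\sum_lv_lu_l\Big)\prod_l\tau_l^{-v_l}=\sum_\alpha c_\alpha(-1)^{\langle\alpha,v\rangle}.
\end{equation}
Let $2^s=16h$. Draw $v^1,\dots,v^s\in\{0,1\}^r$ uniformly, and assign $\alpha$ to the bucket $H(\alpha)=(\langle\alpha,v^i\rangle\bmod2)_{i\le s}$. Sample $\psi$ on the $r+1$ cubes with generators $v^i$ whose base point is $0$ or a unit vector. These correspond to cubes in $K_j$. A Walsh--Hadamard transform on each cube gives
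\begin{equation}
y_l(q)=\sum_{H(\alpha)=q}c_\alpha(-1)^{\alpha_l},\qquad0\le l\le r,
\end{equation}
with the convention $\alpha_0=0$. Bucket $q$ \emph{votes} for $(\alpha,c)$ if $c\ne0$, $H(\alpha)=q$, and $y_l(q)=(-1)^{\alpha_l}c$ for all $l$. Repeat this with $R$ independent choices of $H$, and return the pairs that get more than $R/2$ votes.

Call a repetition bad for $\alpha$ if its bucket contains some $\alpha'\ne\alpha$ with $c_{\alpha'}\ne0$. This has probability at most $1/16$. At least half of the repetitions are bad with probability at most $2^R16^{-R/2}=2^{-R}$. So, except with probability $2^{r-R}$, every $\alpha\in\{0,1\}^r$ has a strict majority of repetitions that are not bad. In these, the bucket of $\alpha$ votes for $(\alpha,c_\alpha)$ if $c_\alpha\ne0$, and does not vote otherwise. The output is therefore correct.
\end{IEEEproof}

We now define the samples. A \emph{budget} is a power of two that is at most $k$. For each layer $j$ and budget $b$, let $Z_j(b)$ consist of $R$ random cubes of size $8b$ in $G$. All the $W_j(h)$ and $Z_j(b)$ are drawn once, independently given the chain. Put $T_D(B)=\{0\}$ and, for $j<D$,
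\begin{align}
T^+_{j+1}(b)&=T_{j+1}(b)\sqcup Z_{j+1}(b),\\
T_j(B)&=\bigsqcup_{b=1,2,4,\dots,B}\big(W_{j+1}(2B/b)+T^+_{j+1}(b)\big).\label{eq:T}
\end{align}
Each part of (\ref{eq:T}) provides for $2B/b$ children with $b$ terms each.

\begin{lemma}[Size of the sampling pattern]\label{lem:size}
Every $T_j(B)$ has length at most $\Lambda$ and size at most $\Lambda B$, where
\begin{equation}
\Lambda=\prod_{j=1}^D18Rp_j\log(2k)\le(d+1)\,2^{\bigO(\sqrt{\log k}\,\log\log k)}.
\end{equation}
\end{lemma}
\begin{IEEEproof}
Suppose the two bounds hold at depth $j+1$ with a factor $\Lambda_{j+1}\ge1$. Then they hold for $T^+_{j+1}(b)$ with the factor $\Lambda_{j+1}+8R\le9R\Lambda_{j+1}$. The pattern $W_{j+1}(2B/b)$ has length at most $p_{j+1}$ and size at most $2p_{j+1}B/b$, and (\ref{eq:T}) has at most $\log(2k)$ parts. So the bounds hold at depth $j$ with $\Lambda_j=18Rp_{j+1}\log(2k)\Lambda_{j+1}$. Start from $\Lambda_D=1$.
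\end{IEEEproof}

\subsection{Proof of Theorem \ref{th:exact}}

We run Algorithm \ref{alg:l0} at depth $0$, with the empty label, budget $k$ and the values of $f$ on $T_0(k)$. In the algorithm, $e_\mu$ is the sum of the terms of $e$ whose labels begin with $\mu$.

\begin{algorithm}[!t]
\KwData{depth $j$; label $\nu$; budget $B$; values $F$ on $T_j(B)$}
\KwResult{a signal $e$ with at most $B$ terms}
\If{$j=D$}{return $F(0)\chi_\xi$ if $\nu$ is the label of some $\chi_\xi$, and $0$ otherwise\;}
$e\leftarrow0$\;
\For{$b=1,2,4,\dots,B$}{
$h\leftarrow2B/b$\;
compute $\rho=F-e$ on $W_{j+1}(h)+T^+_{j+1}(b)$\;
\For{$t\in T^+_{j+1}(b)$}{
apply \textsc{Split} to $w\mapsto\rho(t+w)$\;
$c_\mu(t)\leftarrow$ the value returned for $\mu$, or $0$\;}
$A\leftarrow$ the labels returned for at least one $t$\;
\lIf{$|A|>h$}{return $0$}
\For{$\mu\in A$, in parallel}{
$e_\mu\leftarrow$ Tree-$\ell_0(j+1,\mu,b,c_\mu+e_\mu)$\;}
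\lIf{$e$ has more than $B$ terms}{return $0$}}
return $e$\;
\caption{Tree-$\ell_0$}
\label{alg:l0}
\end{algorithm}

Whatever its input, a call returns at most $B$ terms, and their labels all begin with $\nu$. A call whose budget is too small may return a wrong answer, but the error is confined to its own component. A later round overwrites it. Because $e_\mu$ is added back, that later call receives the true component and not the earlier error.

\begin{lemma}[Correctness of Tree-$\ell_0$]\label{lem:correct}
Fix a chain with the property in Lemma \ref{lem:plain}. With probability at least $31/32$, the algorithm returns $f$.
\end{lemma}
\begin{IEEEproof}
Call $(j,\nu,B)$ \emph{adequate} if $f_\nu$ is nonzero and has at most $B$ terms. For each adequate triple, consider the call whose input is the true values of $f_\nu$. We show that all these calls return $f_\nu$ with the stated probability. If $f=0$, every set $A$ is empty and there is nothing to prove.

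Fix such a call with $j<D$. For a child $\mu$ of $\nu$, let $m_\mu$ be the number of terms of $f_\mu$. The invariant at the start of round $b$ is
\begin{quote}
$I(b)$: for every child $\mu$, either $e_\mu=f_\mu$, or else $m_\mu>b/2$ and $e_\mu$ has at most $b/2$ terms.
\end{quote}
It holds for $b=1$, when $e=0$.

Assume $I(b)$. Since $\sum_\mu m_\mu\le B$, the residual $\rho=f_\nu-e$ has at most $2B/b=h$ nonzero components $\rho_\mu$. If layer $j+1$ is plain, it has at most one. By (\ref{eq:components}), every function $w\mapsto\rho(t+w)$ is then a valid input for \textsc{Split}, with coefficients $\rho_\mu(t)$.

Call the round \emph{faulty} if $I(b)$ holds at its start and one of the following happens:
\begin{enumerate}
\item \textsc{Split} errs for some $t\in T^+_{j+1}(b)$;
\item for some child with $m_\mu\le b$, the function $\rho_\mu$ is nonzero but vanishes on $Z_{j+1}(b)$.
\end{enumerate}
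At the start of the round, $e$ depends only on the patterns of layers beyond $j+1$ and on $W_{j+1}(2B/b')$ and $Z_{j+1}(b')$ for $b'<b$. Hence $Z_{j+1}(b)$ is independent of $e$, and $W_{j+1}(h)$ is independent of the pair $(e,T^+_{j+1}(b))$. In the second event, $\rho_\mu$ has at most $2b$ terms. Lemmas \ref{lem:split} and \ref{lem:cancel} therefore bound the probability of a fault by
\begin{equation}
\Lambda k\,2^{r-R}+k\,4^{-R}.
\end{equation}
The adequate calls have at most $Dk\log^2(2k)$ rounds in total. Since $d\le k$, we have $\log\Lambda=\bigO(\log C\cdot\log k)$, while $R=C\log k$. For large $C$, no round is faulty with probability at least $31/32$.

Assume that no round is faulty, and use downward induction on $j$. At depth $D$, the component is a single term, and its coefficient is its value at $0$.

Let $j<D$ and assume $I(b)$. Then $c_\mu=\rho_\mu$ on $T^+_{j+1}(b)$. Thus $|A|\le h$, and the recursive call for $\mu\in A$ receives the true values of $\rho_\mu+e_\mu=f_\mu$. There are three cases.
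\begin{itemize}
\item If $e_\mu=f_\mu$, then $\mu\notin A$ and $e_\mu$ is unchanged.
\item If $e_\mu\ne f_\mu$ and $m_\mu\le b$, then $\mu\in A$. Its call is adequate and returns $f_\mu$.
\item If $e_\mu\ne f_\mu$ and $m_\mu>b$, then $e_\mu$ ends the round with at most $b$ terms, whether or not it is replaced.
\end{itemize}
In every case $e_\mu$ now has at most $m_\mu$ terms, so $e$ has at most $B$ terms and the call continues. Moreover, $I(2b)$ holds. Finally, $I(2B)$ and $m_\mu\le B$ give $e=f_\nu$.
\end{IEEEproof}

\begin{lemma}[Cost of Tree-$\ell_0$]\label{lem:cost}
Every run takes $k^\gamma\Lambda^{\bigO(1)}\poly(L)$ operations.
\end{lemma}
\begin{IEEEproof}
Consider one round of a call with budget $B$. By Lemmas \ref{lem:eval} and \ref{lem:size}, evaluating $e$ costs $\bigO(\Lambda(\Lambda B)^\gamma L)$. Evaluating the $e_\mu$, $\mu\in A$, on $T_{j+1}(b)$ costs $\bigO(h\Lambda(\Lambda b)^\gamma L)$, which is of no larger order. The calls to \textsc{Split} and the sorting of labels cost $\Lambda B\poly(L)$. Apart from recursion, the whole call thus costs at most $Bk^{\gamma-1}\Lambda^{\bigO(1)}\poly(L)$.

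The recursive calls of one round have total budget at most $hb=2B$. So the calls at depth $j$ have total budget at most $k(2\log2k)^j\le k\Lambda$. Summing over the depths gives the bound.
\end{IEEEproof}

By Lemmas \ref{lem:plain} and \ref{lem:correct}, the algorithm succeeds with probability at least $15/16$. It reads at most $\Lambda k$ points, chosen without reference to $f$. Since $\Lambda\le(d+1)k^{o(1)}$ and $\gamma<1.63$, Theorem \ref{th:exact} follows.

\section{Recovery in the presence of noise}\label{sec:noise}

For a signal that is not sparse, energy takes the place of the number of terms. We divide the spectrum into about $Q$ parts, each with at most a $1/Q$ fraction of the energy, and filter all parts with shared cubes of size $Q$. Cancellation appears in a new form: the energy of a part may sit on rare points that the samples miss. Clipping the signal removes this difficulty.

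Fix a chain $\{0\}=K'_0\subset\dots\subset K'_L=G$ in which every step has index two. One is obtained by adding the multiples $n/2,n/4,\dots,1$ of each unit vector in turn. The characters of these groups form a binary tree of depth $L$.

Let $\kappa=\lceil4/\varepsilon\rceil$ and $\eta=1/(32\kappa)$. Constants in this section may depend on $\kappa$. Let $Q$ be the least power of two that is at least $(2/\eta)(4k)^{1/\kappa}$, and put
\begin{equation}
B_i=k\Big(\frac2{\eta Q}\Big)^i,\qquad0\le i\le\kappa.
\end{equation}
Then $2^{-\kappa}/4\le B_\kappa\le1/4$ and $Q^iB_i=\bigO(k)$. Let $M_i$ be the least power of two that is at least $63Q^3LB_i/\eta^3$.

For $i<\kappa$ and $0\le j<L$, draw independent random cubes $C_{i,j}$ of size $M_i$ in $G\times K'_j$, and $H_{i,j}$ of size $Q$ in $K'_j$. All calls to Algorithm \ref{alg:l2} at level $i$ use these same cubes. For a character $\nu$ of $K'_j$ and the clipped signal $g^\circ$, define
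\begin{align}
\tilde m(\nu)&=\mathrm{Re}\avg_{(t,w)\in C_{i,j}}g^\circ(t+w)\,\overline{g^\circ(t)\,\nu(w)},\label{eq:mass}\\
g^\nu(t)&=\avg_{w\in H_{i,j}}g^\circ(t+w)\,\overline{\nu(w)}.\label{eq:filter}
\end{align}

\begin{algorithm}[!t]
\KwData{level $i$; samples of a signal $g$}
\KwResult{a sparse estimate $z$ of $\hat g$}
\lIf{$i=\kappa$}{return $0$}
$g^\circ(t)\leftarrow g(t)$ if $|g(t)|\le B_i/\eta$, and $0$ otherwise\;
starting at the root, expand every visited $\nu$ of depth less than $L$ with $\tilde m(\nu)\ge2B_i/(3Q)$\;
return $0$ as soon as more than $3Q$ nodes are expanded at one depth\;
\For{each visited $\nu$ that was not expanded}{
\eIf{$\nu=\chi_\xi$ has depth $L$}{
$z(\xi)\leftarrow\avg_{(t,0)\in C_{i,0}}g^\circ(t)\overline{\chi_\xi(t)}$\;}{
run Tree-$\ell_2(i+1,g^\nu)$\;
copy to $z$ the entries whose characters restrict to $\nu$\;}}
return $z$\;
\caption{Tree-$\ell_2$}
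\label{alg:l2}
\end{algorithm}

\subsection{Technical lemmas}

\begin{lemma}[Progress at one level]\label{lem:level}
Let $i<\kappa$, and fix $g$ with $\|g\|^2\le B_i$.
\begin{enumerate}
\item Clipping changes each Fourier coefficient by at most $\eta$.
\item With probability at least $1-\eta$, the search finishes, and each of its leaves $\nu$ of depth less than $L$ has $\|g^\circ_\nu\|^2\le B_i/Q$.
\item Fix $\nu$ of depth less than $L$ with $\|g^\circ_\nu\|^2\le B_i/Q$. Then $g^\nu$ and $g^\circ$ have the same coefficient at every character that restricts to $\nu$. With probability at least $1-\eta$, also $\|g^\nu\|^2\le B_{i+1}$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Pointwise, $|g-g^\circ|\le\eta|g|^2/B_i$. Thus $\E|g-g^\circ|\le\eta$, which gives the first claim. Also $\|g^\circ\|^2\le B_i$.

By (\ref{eq:components}), the mean of $\tilde m(\nu)$ is $\E_tg^\circ_\nu(t)\overline{g^\circ(t)}=\|g^\circ_\nu\|^2$. By Lemma \ref{lem:avg} and the clipping, its variance is at most $(B_i/\eta)^2B_i/M_i$. It therefore deviates by more than $B_i/(3Q)$ with probability at most $9Q^2B_i/(\eta^2M_i)$.

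Call $\nu$ heavy if $\|g^\circ_\nu\|^2\ge B_i/(3Q)$. There are at most $3Q$ heavy nodes at each depth. The root and the children of heavy nodes form a fixed set of at most $7QL$ nodes. By the choice of $M_i$, all estimates on this set are within $B_i/(3Q)$ of their means with probability at least $1-\eta$. On this event, induction on the depth shows that only nodes of this set are visited and only heavy nodes are expanded. A node that fails the test has energy at most $B_i/Q$. This gives the second claim.

The filter (\ref{eq:filter}) multiplies the coefficient at $\xi$ by the cube average of $\chi_\xi\overline\nu$. This is $1$ if $\chi_\xi$ restricts to $\nu$. Otherwise it has mean zero and second moment at most $1/Q$, by Lemma \ref{lem:avg}. Hence $\E\|g^\nu\|^2\le2B_i/Q=\eta B_{i+1}$, and Markov's inequality gives the third claim.
\end{IEEEproof}

\begin{lemma}[Accuracy of Tree-$\ell_2$]\label{lem:acc}
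Let $\|g\|^2\le k$ and fix $\xi$. With probability at least $15/16$, the call at level $0$ returns $z$ with $|z(\xi)-\hat g(\xi)|\le17/32$.
\end{lemma}
\begin{IEEEproof}
The leaves of a finished search partition the characters. Follow the leaf containing $\chi_\xi$ through the recursion. The signal reaching level $i$ depends only on cubes of earlier levels, and the leaf chosen at level $i$ does not depend on the $H_{i,j}$.

Suppose that this signal has energy at most $B_i$ and that the search succeeds. If the leaf has depth less than $L$, Lemma \ref{lem:level} shows that the next signal has energy at most $B_{i+1}$, except with probability $\eta$. If the leaf has depth $L$, then $z(\xi)$ is a cube average of variance at most $B_i/M_i$. That average differs from the clipped coefficient by more than $1/2$ with unconditional probability at most $4B_i/M_i\le\eta$.

The search fails with probability at most $\eta$ at each level, and so does the filter. For the cube average, the bound $4B_i/M_i$ is in fact below $\eta^3$. Likewise the search bound has slack, since its fixed set has at most $6QL+1$ nodes. As $Q\ge64$, the search and the average together fail with probability at most $\eta$. All failures together thus have probability at most $2\kappa\eta=1/16$.

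In their absence, clipping changes the coefficient at $\xi$ by at most $\kappa\eta=1/32$ in total. The recursion ends either with an estimate of error at most $1/2$, or at level $\kappa$. In the latter case the coefficient has modulus at most $\sqrt{B_\kappa}\le1/2$, and the answer $0$ again has error at most $1/2$.
\end{IEEEproof}

\begin{lemma}[Cost of Tree-$\ell_2$]\label{lem:cost2}
The call at level $0$ samples a pattern that is independent of $g$ and has length $\poly(L)$. The size of this pattern and the number of operations are both $k^{1+\varepsilon}\poly(L)$.
\end{lemma}
\begin{IEEEproof}
As $(t,w)$ runs over $C_{i,j}$, both $t$ and $t+w$ run over cubes in $G$. Let $P_\kappa$ be empty. Let $P_i$ consist of these $2L$ cubes and the patterns $H_{i,j}+P_{i+1}$ for $j<L$. The values of $g$ on $P_i$ determine the search and the values of every $g^\nu$ on $P_{i+1}$.

The length of $P_0$ is $\bigO(L^\kappa)$. The sizes satisfy
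\begin{equation}
|P_i|=2LM_i+LQ|P_{i+1}|.
\end{equation}
Since $Q^iM_i=\bigO(kQ^3L)$, it follows that $Q^i|P_i|\le kQ^3\poly(L)$.

A call visits $\bigO(QL)$ nodes and spends $\bigO(L|P_i|)$ operations on each, apart from recursion. There are $\bigO((QL)^i)$ calls at level $i$. The total is $kQ^4\poly(L)$, and $Q^4=\bigO(k^\varepsilon)$.
\end{IEEEproof}

\subsection{Proofs of Theorems \ref{th:heavy} and \ref{th:noise}}

\begin{IEEEproof}[Proof of Theorem \ref{th:heavy}]
Apply Tree-$\ell_2$ independently $S$ times to $g=\sqrt k\,f/U$, where $S$ is the least odd integer above $L+\log(1/\delta)$. Take coordinatewise medians of the real and imaginary parts. Only coordinates listed by some run have to be processed.

By Lemma \ref{lem:acc}, half of the runs fail at a given $\xi$ with probability at most $2^S16^{-S/2}\le\delta/N$. Otherwise the median has error at most $17\sqrt2/32<1$. Take a union bound over $\xi$ and rescale. Lemma \ref{lem:cost2} gives the cost.
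\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem \ref{th:noise}]
We may assume $\varepsilon\le0.002$. Let $\mathcal H=\{\xi:|\hat f(\xi)|>\sigma\}$. The bound on $\hat f_{-k}$ gives $|\mathcal H|\le2k$. The energy of $\hat f$ outside $\mathcal H$ is at most $2k\sigma^2$, since at most $k\sigma^2$ comes from the $k$ largest entries and at most $k\sigma^2$ from the rest.

We maintain a signal $e$ with $\hat e$ supported on $\mathcal H$, and a number $\theta$ with $\|\hat f-\hat e\|_\infty\le\theta$. Initially $e=0$ and $\theta=\Gamma\sigma$. While $\theta\ge8\sigma$,
\begin{equation}
\|f-e\|^2\le2k\theta^2+2k\sigma^2\le4k\theta^2.
\end{equation}
Apply Theorem \ref{th:heavy} to $f-e$ with fresh cubes, $U=2\theta\sqrt k$ and $256k$ in place of $k$. This gives $z$ with error at most $\theta/8$. Add $z(\xi)$ to $\hat e(\xi)$, in parallel, wherever $|z(\xi)|>\theta/4$.

Outside $\mathcal H$ we have $|z(\xi)|\le\sigma+\theta/8\le\theta/4$, so the support stays in $\mathcal H$. Updated entries now have error at most $\theta/8$, and the others at most $3\theta/8$. We may therefore halve $\theta$.

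After $\bigO(\log\Gamma)$ rounds, $\theta<8\sigma$ and $\|f-e\|^2\le130k\sigma^2$. Choose $\delta$ so that all rounds succeed with probability $0.9$, and stop if $e$ ever has more than $2k$ terms. By Lemmas \ref{lem:eval} and \ref{lem:cost2}, evaluating $e$ for one run of Tree-$\ell_2$ costs $k^{\gamma(1+\varepsilon)}\poly(L)$. Finally, $\gamma(1+\varepsilon)<1.63$.
\end{IEEEproof}

\subsection{Discussion}\label{sec:discussion}

\subsubsection{The conditional lower bound does not apply to cubes}
The hardness result of \cite{BKMNYZ} concerns evaluation at arbitrary points. Our frequencies are arbitrary, but the points are chosen by the algorithm and lie on a few cubes. Theorem \ref{th:exact} is therefore consistent with the Orthogonal Vectors Hypothesis.

\subsubsection{Only the residual costs more than almost linear time}
The exponent $\gamma$ enters only through Lemma \ref{lem:eval}. If that lemma held with some smaller exponent $\gamma'\ge1$, then the proofs would replace $1.63$ by any number greater than $\gamma'$.

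\subsubsection{A small signal-to-noise ratio needs no residual}
Under the hypotheses of Theorem \ref{th:noise}, we have $\|f\|^2\le k(\Gamma^2+1)\sigma^2$. One application of Theorem \ref{th:heavy} then gives $\ell_\infty$ error $\sigma$ in $(k\Gamma^2)^{1+\varepsilon}\poly(\log N)$ operations. This is almost linear when $\Gamma=k^{o(1)}$, and it uses no matrix multiplication.

\section{Conclusions and future work}

Sparse Fourier transforms on $\Z_n^d$, with $n$ a power of two, can be computed in strongly subquadratic time from almost linearly many samples in every dimension. This holds for exactly sparse signals and in the presence of arbitrary noise. The coefficients that are large relative to the total energy can be found in almost linear time.

These bounds are asymptotic, and we report no experiments. They rely on fast matrix multiplication and have large logarithmic factors. Tree-$\ell_0$ also relies on exact zero tests, so Theorem \ref{th:noise} is the statement to use for inexact samples. It remains open whether exact recovery is possible in almost linear time, and whether the factor $k^{o(1)}$ in the number of samples can be made polylogarithmic at subquadratic cost.

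\begin{thebibliography}{99}
\bibitem{MT} R. Mendoza-Smith and J. Tanner, ``Expander $\ell_0$-decoding,'' arXiv:1508.01256, 2015.
\bibitem{GL} O. Goldreich and L. Levin, ``A hard-core predicate for all one-way functions,'' in \emph{STOC}, 1989.
\bibitem{KM} E. Kushilevitz and Y. Mansour, ``Learning decision trees using the Fourier spectrum,'' \emph{SIAM J. Comput.}, vol. 22, 1993.
\bibitem{GGIMS} A. Gilbert, S. Guha, P. Indyk, S. Muthukrishnan, and M. Strauss, ``Near-optimal sparse Fourier representations via sampling,'' in \emph{STOC}, 2002.
\bibitem{HIKP} H. Hassanieh, P. Indyk, D. Katabi, and E. Price, ``Nearly optimal sparse Fourier transform,'' in \emph{STOC}, 2012.
\bibitem{Levin} L. Levin, ``Randomness and nondeterminism,'' \emph{J. Symbolic Logic}, vol. 58, 1993.
\bibitem{AZKK} A. Amrollahi, A. Zandieh, M. Kapralov, and A. Krause, ``Efficiently learning Fourier sparse set functions,'' in \emph{NeurIPS}, 2019.
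\bibitem{KVZ} M. Kapralov, A. Velingker, and A. Zandieh, ``Dimension-independent sparse Fourier transform,'' in \emph{SODA}, 2019.
\bibitem{BKMNYZ} K. Bringmann, M. Kapralov, M. Makarov, V. Nakos, A. Yagudin, and A. Zandieh, ``Traversing the FFT computation tree for dimension-independent sparse Fourier transforms,'' in \emph{SODA}, 2023.
\bibitem{LU} F. Le Gall and F. Urrutia, ``Improved rectangular matrix multiplication using powers of the Coppersmith--Winograd tensor,'' in \emph{SODA}, 2018.
\bibitem{NZ} M. N\"usken and M. Ziegler, ``Fast multipoint evaluation of bivariate polynomials,'' in \emph{ESA}, 2004.
\bibitem{IK} P. Indyk and M. Kapralov, ``Sample-optimal Fourier sampling in any constant dimension,'' in \emph{FOCS}, 2014.
\bibitem{Kap} M. Kapralov, ``Sparse Fourier transform in any constant dimension with nearly-optimal sample complexity in sublinear time,'' in \emph{STOC}, 2016.
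\bibitem{NSW} V. Nakos, Z. Song, and Z. Wang, ``(Nearly) sample-optimal sparse Fourier transform in any dimension; RIPless and filterless,'' in \emph{FOCS}, 2019.
\bibitem{SHV} R. Scheibler, S. Haghighatshoar, and M. Vetterli, ``A fast Hadamard transform for signals with sublinear sparsity in the transform domain,'' \emph{IEEE Trans. Inf. Theory}, vol. 61, 2015.
\bibitem{CI} M. Cheraghchi and P. Indyk, ``Nearly optimal deterministic algorithm for sparse Walsh--Hadamard transform,'' in \emph{SODA}, 2016.
\bibitem{KPV} L. K\"ammerer, D. Potts, and T. Volkmer, ``High-dimensional sparse FFT based on sampling along multiple rank-1 lattices,'' \emph{Appl. Comput. Harmon. Anal.}, vol. 51, 2021.
\bibitem{AGS} A. Akavia, S. Goldwasser, and S. Safra, ``Proving hard-core predicates using list decoding,'' in \emph{FOCS}, 2003.
\bibitem{XH} W. Xu and B. Hassibi, ``Efficient compressive sensing with deterministic guarantees using expander graphs,'' in \emph{IEEE Information Theory Workshop}, 2007.
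\bibitem{Zippel} R. Zippel, ``Probabilistic algorithms for sparse polynomials,'' in \emph{EUROSAM}, 1979.
\bibitem{BT} M. Ben-Or and P. Tiwari, ``A deterministic algorithm for sparse multivariate polynomial interpolation,'' in \emph{STOC}, 1988.
\bibitem{KL} E. Kaltofen and Y. N. Lakshman, ``Improved sparse multivariate polynomial interpolation algorithms,'' in \emph{ISSAC}, 1988.
\bibitem{GG} J. von zur Gathen and J. Gerhard, \emph{Modern Computer Algebra}, 3rd ed. Cambridge University Press, 2013.
\bibitem{Moenck} R. Moenck, ``On the efficiency of algorithms for polynomial factoring,'' \emph{Math. Comp.}, vol. 31, 1977.
\end{thebibliography}
\end{document}
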